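\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\Var}{\mathop{\rm Var}}
\newcommand{\Cov}{\mathop{\rm Cov}}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\rr}{\varrho}
\newcommand{\tD}{\widetilde\Delta}
\newcommand{\sect}[1]{\bigskip\begin{center}\large #1\end{center}\smallskip}
\newcommand{\pf}{\emph{Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\begin{center}
{\large\bf LIMIT THEOREM FOR THE MAXIMAL FLUCTUATION OF\\[.4pc]
RANDOM PARTITIONS UNDER THE PLANCHEREL MEASURE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sect{1. INTRODUCTION}

We identify a partition $\lambda=(\lambda_1\ge\lambda_2\ge\dots)$ of
$n=|\lambda|$ with its Young diagram. If $d_\lambda$ counts the standard
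tableaux of this shape, the \emph{Plancherel measure} gives $\lambda$ the
weight $P_n(\lambda)=d_\lambda^2/n!$. It is the law of the
Robinson--Schensted shape of a uniform random permutation. Diagrams will be
rotated by $45^\circ$, so that the boundary of $\lambda$ is the graph of the
piecewise linear function with values
$$
\lambda(x)=x+2\,\#\{i:\lambda_i-i\ge x\},\qquad x\in\mathbb Z .
$$
By the law of large numbers of Logan and Shepp \cite{LS} and Vershik and Kerov
\cite{VK}, $\lambda(\sqrt n\,u)/\sqrt n$ converges uniformly, in probability, to
$$
\Omega(u)=\frac2\pi\Bigl(u\arcsin\frac u2+\sqrt{4-u^2}\Bigr)\quad(|u|\le2),
\qquad \Omega(u)=|u|\quad(|u|\ge2).
$$
Two limit theorems describe the fluctuation
$\tD_n(u)=\lambda(\sqrt n\,u)-\sqrt n\,\Omega(u)$. Kerov \cite{K,IO} proved
that its integrals against polynomials converge jointly in law to those of the
generalized Gaussian process
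\begin{equation}\label{kerov}
\tD(u)=\frac2\pi\sum_{k\ge2}\frac{\xi_k\sin k\theta}{\sqrt k},\qquad
u=2\cos\theta,
\end{equation}
where the $\xi_k$ are independent standard normal variables. Bogachev and Su
\cite{BS} showed that $\pi\tD_n(u)/\sqrt{\log n}$ is asymptotically standard
normal at each $u\in(-2,2)$, with logarithmic correlations between points.
They also observed that this convergence is not uniform. Thus neither theorem
describes the quantity with which the law of large numbers is concerned, the
uniform distance from the limit shape. Determinantal concentration bounds
$\max|\tD_n|$ in the bulk by $O(\log n)$, and rigidity with an error
$n^\varepsilon$ holds for a wide class of discrete ensembles \cite{GH}.

For random unitary matrices the corresponding question is the conjecture of
Fyodorov, Hiary and Keating \cite{FHK}: the centred maximum of the logarithm of
the characteristic polynomial should converge to a randomly shifted Gumbel
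law. Tightness was proved in \cite{CMN}, and convergence in law by Paquette and
Zeitouni \cite{PZ}; see also \cite{LNPZ}. These proofs rest on the independence
of the Verblunsky coefficients. For the GUE and for Wigner matrices the leading
order was found in \cite{CFLW,BLZ}. For Gaussian logarithmically correlated
fields, convergence in law is proved in \cite{BDZ,BL,Ma,DRZ}.

In this paper we prove convergence in law for Plancherel partitions, which have
no known representation by independent coefficients of this kind. The random
shift turns out to be a function of Kerov's process.

\sect{2. MAIN RESULTS}

For a compact interval $I\subset(-2,2)$ of positive length, set
$$
a_n=\log n-\tfrac32\log\log n,\qquad
M_n^\pm(I)=\pi\max_{u\in I}\bigl(\pm\tD_n(u)\bigr)-a_n .
$$

\begin{theorem}\label{th1}
There are random variables $\mathcal Z_\pm(I)\in(0,\infty)$, which are
measurable functions of Kerov's process \eqref{kerov}, such that under $P_n$
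\begin{align*}
M_n^\pm(I)&\stackrel d\longrightarrow\mathcal G+\log\mathcal Z_\pm(I),\\
\pi\max_{u\in I}|\tD_n(u)|-a_n&\stackrel d\longrightarrow
\mathcal G+\log\bigl(\mathcal Z_+(I)+\mathcal Z_-(I)\bigr).
\end{align*}
Here $\mathcal G$ is independent of $\tD$ and
$P(\mathcal G\le y)=\exp(-e^{-y})$.
\end{theorem}

This follows, with $\mathcal Z_\pm(I)=\int_I c_\pm\,dZ_\pm$, from the joint
limit theorem below.

\begin{theorem}\label{th2}
There are continuous functions $c_\pm>0$ on $(-2,2)$ and nonatomic random
measures $Z_\pm$, which are functions of $\tD$ and almost surely give every such
interval a positive finite mass, with the following property. Let
$I_1,\dots,I_q$ have disjoint interiors and let $y_i^\pm\in\mathbb R$. Let $F$
be a bounded continuous function of finitely many integrals against test
functions from $C_c^\infty(-2,2)$. Then
$$
E_n\Bigl[F(\tD_n)\prod_{i,\pm}\mathbf 1\{M_n^\pm(I_i)\le y_i^\pm\}\Bigr]
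\longrightarrow
E\Bigl[F(\tD)\exp\Bigl(-\sum_{i,\pm}e^{-y_i^\pm}\!\int_{I_i}c_\pm\,dZ_\pm
\Bigr)\Bigr].
$$
\end{theorem}

\begin{remark}\normalfont
The measures $Z_\pm$ are built in Sect.~7 from the formal densities
$e^{\pm\pi\tD}$, using the derivative normalization of critical Gaussian
multiplicative chaos \cite{DRSV}. The limit is taken along dyadic intervals in
a weak sense, and we do not compare it with other regularizations. The
functions $c_\pm$ are defined by a limit involving the discrete sine process,
and we have no closed formula for them. The edges $u=\pm2$ are not treated.
\end{remark}

The outline of the proof, with a barrier and a derivative martingale, comes from
Bramson \cite{Br} and Lalley and Sellke \cite{LSe}. Our treatment of the
linearized recursion between moving walls is a probabilistic form of
\cite{NRR}. Three tools take the place of independence.
\begin{itemize}
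\item Nekrasov's loop equation \cite{Ne,BGG}, applied to test functions that
vanish on an interval, yields a Gaussian Markov property (Sect.~4).
\item Negative association controls pairs of high points (Sect.~5).
\item The finite propagation speed of a quantum evolution, used as in
Fredenhagen's cluster theorem \cite{Fr}, makes distant maxima independent given
Kerov's process (Sect.~6).
\end{itemize}

\sect{3. POISSONIZATION}

Let $\PP=\PP_N$ be the mixture of the measures $P_n$ in which $n$ is Poisson
with mean $N^2$. Put
$$
H(x)=\pi\bigl(\lambda(x)-N\Omega(x/N)\bigr),\qquad
\langle H,w\rangle=\int Hw\,dx,\qquad x=2N\cos\theta .
$$
Under $\PP$ the \emph{particles} $\lambda_i-i$ form a determinantal process
\cite{BOO,J}. With $J_x=J_x(2N)$ the Bessel function and $\psi_k(x)=J_{x+k}$,
its kernel is the orthogonal projection
$$
K=\sum_{k\ge1}\psi_k\psi_k^*,\qquad
K(x,y)=N\,\frac{J_xJ_{y+1}-J_{x+1}J_y}{x-y}\quad(x\ne y).
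$$
Near $2N\cos\theta$ the process converges to the discrete sine process of
density $\theta/\pi$, locally uniformly in $\theta\in(0,\pi)$. We use two facts
from \cite{Ly}. Projection processes are negatively associated: increasing
events on disjoint sets of sites are nonpositively correlated, and so are
decreasing ones. Also, processes with nested projections admit a monotone
coupling.

Fix a compact interval $I_0\subset(-2,2)$ with dyadic endpoints. The
\emph{bulk} is $N$ times a fixed compact neighbourhood of $I_0$ in $(-2,2)$.
There $J_x^2\le C/N$, and this persists on a slightly larger neighbourhood.
Constants $C,c>0$ may depend on $I_0$.

A \emph{window} is an interval $W$ with integer endpoints in the bulk. A
\emph{pattern function} on $W$ is a function of the occupation numbers of the
sites $x$ with $[x,x+1]\subset W$. Examples are the differences $H(x)-H(x')$
with $x,x'\in W$. Since $\lambda(x)-x$ is even for integer $x$, the variable
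$e^{iH(x)}$ is then nonrandom.

\begin{lemma}\label{L1}
{\rm(a)} $|\EE H(x)|\le C$ for all real $x$.

{\rm(b)} If $w$ is real and $|a|\,\|w\|_1\le A$, then
$\log\EE e^{a\langle H,w\rangle}\le C_A(1+a^2\Var\langle H,w\rangle)$. Hence
$\EE\exp(|\langle H,w\rangle|/[w])\le C$, where
$[w]=\|w\|_1+(\Var\langle H,w\rangle)^{1/2}$.

{\rm(c)} Always $\Var\langle H,w\rangle\le CN^2\|w\|_\infty^2$. Suppose
$\int w=0$. If $|w|\le R/(R+|x-x_0|)^2$ with $x_0$ in the bulk and
$1\le R\le N$, then $[w]\le C$. If $w$ is supported in a window $W$, then
$$
[w]^2\le C\|w\|_1^2-C\iint\log|x-y|\,w(x)w(y)\,dx\,dy
\le C'|W|^{2/3}\|w\|_{3/2}^2 .
$$
\end{lemma}

\pf (a) We have $\EE\lambda(x)=\sum_l|l-x|J_l^2$, while $N\Omega(x/N)$ is the
mean of $|2N\cos\vartheta-x|$ for a uniform angle $\vartheta$. The two laws
involved have characteristic functions $J_0(4N\sin\frac\omega2)$ and
$J_0(2N\omega)$. Since $|t|=\frac2\pi\int_0^\infty(1-\cos\omega t)\,
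\omega^{-2}d\omega$,
$$
|\EE H(x)|\le C+C\int_0^1\min(N\omega^3,1)(N\omega)^{-1/2}\omega^{-2}d\omega
\le C' .
$$

(b) This is a variant of an estimate in \cite{BD}. Up to a constant,
$\langle H,w\rangle$ is the sum over the particles of $F(x)$, where $F(x)/2\pi$
is the mean of $\int_{-\infty}^{\,\cdot}w$ over $[x,x+1]$. By truncation we may
assume that $F$ has finite support. Tilting by $e^{\tau\sum F}$ gives the
process of the orthogonal projection $K_\tau$ onto
$e^{\tau F/2}\,{\rm Ran}\,K$. The second derivative of the logarithm of the
Laplace transform is the squared Hilbert--Schmidt norm of
$$
(1-K_\tau)FK_\tau=(1-K_\tau)\,e^{\tau F/2}\,(1-K)FK\,e^{-\tau F/2}K_\tau .
$$
It is therefore at most $C_A$ times its value at $\tau=0$. Part (a) bounds the
mean.

(c) Let $q_x=N(J_x^2+J_{x+1}^2)$. Then $\sum q_x=2N$, $q_x\le C$ near the bulk,
and
$$
\Var\langle H,w\rangle\le C\sum_{x\ne y}q_xq_y
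\Bigl(\frac{F(x)-F(y)}{x-y}\Bigr)^2 .
$$
The first claim follows. In the second, the difference quotient is at most
$CR/((R+|x-x_0|)(R+|y-x_0|))$. In the third, pairs near the bulk contribute at
most a multiple of the squared $H^{1/2}$ seminorm of the primitive of $w$, which
is the logarithmic energy. The other pairs contribute $O(\|w\|_1^2)$. The last
inequality follows from the Hausdorff--Young inequality. \qed

\begin{lemma}\label{L2}
Let $\Psi$ be a pattern function on $W$ with $|\Psi|\le1$. Then
$|\partial_N\EE_N\Psi|\le C|W|/N$, and translating the particles by one site
changes $\EE\Psi$ by at most $C|W|/N$.
\end{lemma}

\pf Let $K^-=K-\psi_1\psi_1^*$, and let $e$ be a unit vector in the span of
$\psi_0,\psi_1$. Passing from $K^-$ to $K^-+ee^*$ changes the expectation of
$\Psi$ by a quadratic form $Q(e)$, because determinants are affine in rank one
directions. The monotone coupling gives
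$|Q(e)|\le2\|e\mathbf 1_W\|^2\le C|W|/N$. Translation turns $K$ into $K^-$,
which proves the second claim. Since
$\partial_NK=\psi_0\psi_1^*+\psi_1\psi_0^*$, we have
$\partial_N\EE\Psi=2Q(\psi_0,\psi_1)$, and polarization gives the first. \qed

\sect{4. GAUSSIAN INCREMENTS BETWEEN SCALES}

Label the addable and removable boxes of $\lambda$ by their contents, and put
$$
\mu(x)=\frac{d_{\lambda+x}}{(|\lambda|+1)d_\lambda},\qquad
\nu(y)=\frac{|\lambda|\,d_{\lambda-y}}{d_\lambda},\qquad
S(z)=\sum_x\frac{\mu(x)}{z-x}.
$$
Let $\zeta+\zeta^{-1}=z/N$ with $|\zeta|<1$. Kerov's formulas for the transition
and cotransition measures \cite{K2} read
$$
\frac1{S(z)}=z-\sum_y\frac{\nu(y)}{z-y},\qquad NS(z)=\zeta e^{\delta(z)},\qquad
\delta(z)=\frac1{2\pi}\int\frac{H(x)\,dx}{(z-x)^2}.
$$
Set $\mathcal A_f=N\sum\mu(x)f(x)-N^{-1}\sum\nu(y)f(y)$. The balance relation
$\PP(\lambda)N^2\mu_\lambda(x)=\PP(\lambda+x)\nu_{\lambda+x}(x)$ gives the loop
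equation
\begin{equation}\label{loop}
\EE[\mathcal A_f\Theta]=-\EE\Bigl[N\sum_x\mu(x)f(x)
\bigl(\Theta(\lambda+x)-\Theta(\lambda)\bigr)\Bigr].
\end{equation}
Note that $\mathcal A_1=(N^2-|\lambda|)/N$, so
$\partial_N\EE\Theta=-2\EE[\mathcal A_1\Theta]$. Below, $|D|$ is the Fourier
multiplier $|\omega|$ on the real line.

\begin{lemma}\label{L3}
Let $f$ be supported in an interval of length $R\ge\ell$ in the bulk, with
$|f^{(k)}|\le\ell^{-k}$ for $0\le k\le3$. For $2\le p\le cN$,
\begin{gather*}
\bigl\|\mathcal A_f+\pi^{-1}\langle H,|D|(f\sin\theta)\rangle\bigr\|_p
\le Cp^2R/\ell^2,\\
\bigl\|\langle H,|D|f\rangle\bigr\|_p+
\Bigl\|N\sum\mu f-\pi^{-1}\!\int f\sin\theta\,dx\Bigr\|_p\le CpR/\ell .
\end{gather*}
\end{lemma}

\pf Let $z=x+i\eta$ with $x$ in the bulk and $0<|\eta|\le N$. Lemma~\ref{L1}
gives $\EE e^{c|\eta\delta(z)|}\le C$ when $|\eta|\ge1$. Since
$|S'/S|\le1/|\eta|$, lowering $|\eta|$ from a value $\eta_0$ increases
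$|\delta|$ by at most $\log(\eta_0/|\eta|)+C$. Use the first fact for
$|\eta|\ge Cp$ and the second below this value. For all $\eta$ we get
\begin{gather*}
\|\delta\|_p+\|NS-\zeta\|_p\le Cp/|\eta|,\\
\|NS+(NS)^{-1}-z/N-(\zeta-\zeta^{-1})\delta\|_p\le Cp^2/\eta^2 .
\end{gather*}
Here $NS+(NS)^{-1}-z/N$ is $\mathcal A_{1/(z-\cdot)}$. Take an almost analytic
extension $\tilde f$ with
$|\bar\partial\tilde f|\le C\eta^2\ell^{-3}\mathbf 1\{|\eta|\le\ell\}$, and
write $f(x)=\pi^{-1}\iint\bar\partial\tilde f(z)\,(x-z)^{-1}dA(z)$. Integrating
the bounds against $|\bar\partial\tilde f|$ gives the stated errors. The main
terms come from Stokes' formula in each half-plane, using
$\zeta(x\pm i0)=e^{\mp i\theta}$ and
$\delta(x+i0)+\delta(x-i0)=-|D|H(x)$. \qed

For a window $W$, let $X_W$ be the average of $H$ against the arcsine law on
$W$, whose logarithmic potential is constant on $W$. Put
$$
s=s_W=\log|W|,\qquad \rr=\rr_W=\rr(s)=\min(s,\log N-s).
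$$
From now on $\rr$ is assumed large. For $U\subset W$ write $G=X_U-X_W$ and
$g=\log(|W|/|U|)$. The energy of the difference of the two arcsine laws is $g$,
so $\Var G\le C(1+g)$.

\begin{lemma}\label{L4}
Let $|U|\ge|W|/4$ and $x_0=2N\cos\theta_0\in U$. There is a statistic
$\widetilde G=\langle H,w\rangle$, which is a pattern function on a window of
length at most $2|W|$, such that $\EE\exp(e^{c\rr}|G-\widetilde G|)\le C$ and
the following holds. If $\Psi$ is a pattern function on $U$,
$\Theta=\Psi e^{z\widetilde G}$, $|{\rm Re}\,z|\le A$, $p=\rr^{10}$ and
$1/p+1/p'=1$, then
$$
\Bigl|\EE[\widetilde G\Theta]-2gz\,\EE\Theta-\frac{g}{2\sin\theta_0}\,
\partial_N\EE\Theta\Bigr|\le C_A(1+|z|^2)\,e^{-c\rr}\|\Theta\|_{p'} .
$$
The derivative acts on the measure only.
\end{lemma}

\pf Put $\varepsilon=e^{-\rr/100}$, $\ell=\varepsilon|W|$ and
$R=|W|/\varepsilon$. Enlarge $U$ and $W$ by $\ell$ at both ends, take the
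difference of the two arcsine densities, and convolve it with a smooth
probability density rescaled to $[-\ell,\ell]$. This defines $w$. Translations
and dilations act H\"older continuously on the arcsine density in $L^{3/2}$, so
Lemma~\ref{L1} gives the bound on $G-\widetilde G$.

The potential $\phi=-\log|\cdot|*w$ satisfies $|D|\phi=\pi w$ and
$|\phi^{(k)}|\le C\ell^{-k}$. It equals a constant $\phi_0$ on $U$, and both
$\phi_0$ and $\int\phi w$ are $g+O(\varepsilon^c)$. For $|x-x_0|\ge2|W|$ we have
$|\phi^{(k)}(x)|\le C|W|\,|x-x_0|^{-k-1}$. Let $f$ be $\phi$, cut off smoothly
between the distances $R/2$ and $R$ from $x_0$. Then $w-\pi^{-1}|D|f$ has
integral zero and is bounded by $C\varepsilon^{1/2}R/(R+|x-x_0|)^2$. Apply
Lemma~\ref{L1} to this function, and Lemma~\ref{L3} to $f$ and to
$f\cdot(\sin\theta-\sin\theta_0)$. Since $R/\ell^2$ and $R^2/(N\ell)$ are at
most $\varepsilon^{-3}e^{-\rr}$, we get
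$$
\|\mathcal A_f+\widetilde G\sin\theta_0\|_p\le Ce^{-c\rr}.
$$

Now use \eqref{loop} with the function $f-\phi_0$. It vanishes on $U$, so the
boxes that contribute do not change $\Psi$. A box added at $x$ increases
$\widetilde G$ by $2\pi\bar w(x)$, where $\bar w$ is the convolution of $w$ with
the unit hat function, and $|\bar w^{(k)}|\le C\ell^{-k-1}$. By Lemma~\ref{L3}
and Taylor's formula,
$$
\Bigl\|N\sum\mu\,(f-\phi_0)(e^{2\pi z\bar w}-1)-2gz\sin\theta_0\Bigr\|_p
\le C_A(1+|z|^2)e^{-c\rr}.
$$
Finally $\mathcal A_{f-\phi_0}=\mathcal A_f-\phi_0\mathcal A_1$ and
$\|\mathcal A_1\|_p\le Cp$. H\"older's inequality completes the proof. \qed

\begin{lemma}\label{L5}
{\rm(a)} Let $1/4\le|U|/|W|\le3/4$, and let $Y$ be a real pattern function on
$U$. If $\mathcal N$ is an independent centred normal variable of variance $2g$,
then
$$
\sup_y|\PP(Y+G>y)-\PP(Y+\mathcal N>y)|\le Ce^{-c\rr}.
$$

{\rm(b)} Let $U\subset W$ be such that $\log(|V|/|U|)+\rr_U\le2\rr_V^{10}$ for
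all windows $V$ between them. For every pattern event $\mathcal B$ on $U$ and
$|a|\le A$,
$$
\EE[\mathbf 1_{\mathcal B}e^{aG}]\le C_A\,e^{a^2g}
\bigl(\PP(\mathcal B)+(1+g)e^{-\rr_U}\bigr).
$$
\end{lemma}

\pf (a) Let $\chi(t)=\EE e^{i\tau Y+it\widetilde G}$. Lemmas \ref{L4} and
\ref{L2} give $\chi'=-2gt\chi+O((1+t^2)e^{-c\rr})$. Integrate from $0$ to
$\tau$ and apply Esseen's smoothing inequality.

(b) Join $U$ to $W$ by $O(1+g)$ nested windows with successive length ratios at
least $1/4$. Then $G$ is a sum of increments. We remove them one at a time,
starting from the largest window. Suppose the current increment $G'$ belongs to
$V'\subset V$ and has logarithmic ratio $g'$, and that the current parameter is
$N'$. Let $\Psi$ be $\mathbf 1_{\mathcal B}+e^{-\rr_U}$ times the exponential of
$a$ times the sum of the lower increments. This is a pattern function on $V'$.
Consider
$$
\Phi(t)=\EE_{N_t}\bigl[\Psi e^{ta\widetilde G'}\bigr],\qquad
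N_t=N'+\frac{(1-t)ag'}{2\sin\theta_0},\qquad 0\le t\le1 .
$$
The parameter has so far moved by $O(1+\log(|W|/|V|))$. Recentring $H$ at $N_t$
therefore changes $\widetilde G'$ only by a constant $O(e^{-\rr_V/2})$.

For $\Theta=\Psi e^{ta\widetilde G'}$, Lemma~\ref{L1}, Jensen's inequality and
the hypothesis give $\log(\|\Theta\|_2/\|\Theta\|_1)\le Cp$, where
$p=\rr_V^{10}$. By interpolation, $\|\Theta\|_{p'}\le C\|\Theta\|_1$. In
$\Phi'$ the derivative of $N_t$ cancels the $\partial_N$ term of
Lemma~\ref{L4}, so
$$
\Phi'=\bigl(2ta^2g'+O(e^{-c\rr_V})\bigr)\Phi .
$$
By H\"older's inequality, replacing $\widetilde G'$ by $G'$ costs a factor
$1+O(e^{-c\rr_V})$. The product of all these factors is bounded. We end with
$C_Ae^{a^2g}(\PP_{N''}(\mathcal B)+e^{-\rr_U})$, where $|N''-N|\le C(1+g)$.
Lemma~\ref{L2} finishes the proof. \qed

\sect{5. THE TAIL OF THE MAXIMUM IN A WINDOW}

Define
$$
Y_W=\max_WH-X_W,\qquad m(s)=2s-\tfrac32\log s,\qquad
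T_W(z)=\PP\bigl(Y_W>m(s)+z\bigr).
$$

\begin{proposition}\label{P1}
For all windows with $\rr$ large enough,
\begin{align}
T_W(z)&\le\rr^{20}e^{-z},&&0\le z\le2\rr,\label{crude}\\
T_W(z)&\le C(z_++\rr^{0.1})\,e^{-z},&&z\le\rr^{0.7}.\label{sharp}
\end{align}
There is a continuous function $\kappa>0$ such that, for $W\ni Nu$ with
$|W|\sim Ne^{-r}$,
\begin{equation}\label{asym}
\lim_{r\to\infty}\limsup_{N\to\infty}\
\sup_{r^{0.2}\le z\le r^{0.7}}\Bigl|\frac{T_W(z)}{ze^{-z}}-\kappa(u)\Bigr|=0,
\end{equation}
uniformly in $u\in I_0$. The same holds for $-H$, with a possibly different
$\kappa$.
\end{proposition}

\pf The sign of $H$ plays no role below.

\emph{Step 1. A first moment bound.} Suppose $\rr\ge s^{0.1}$. Cover $W$ by
windows of large bounded length, on which $Y$ is bounded. Apply
Lemma~\ref{L5}(b) to each of them with $a=1+y/2s$. This gives
\begin{equation}\label{chernoff}
\PP(Y_W>2s+y)\le Ce^{-y-y^2/4s},\qquad -s\le y\le2s .
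\end{equation}
In particular \eqref{crude} holds when $\rr\ge s^{0.1}$.

\emph{Step 2. The recursion.} Put $v_W(y)=e^y\,\PP(Y_W>2s+y)$ and
$b(s)=-\frac32\log s$. Thus $v_W(b(s)+z)=s^{-3/2}e^zT_W(z)$. Split $W$ into
adjacent windows $W_1,W_2$ of length at least $|W|/4$, with logarithmic ratios
$g_1,g_2$. Then $Y_W=\max_i(Y_{W_i}+X_{W_i}-X_W)$. Let $Q_W(z)$ be the
probability that both terms of this maximum exceed $m(s)+z$, and let
$\varphi_v$ be the centred normal density of variance $v$. For $y=b(s)+z$ with
$z\le\rr^{0.8}$, Lemma~\ref{L5}(a) gives
\begin{equation}\label{rec}
v_W(y)=\sum_i\frac{|W_i|}{|W|}\,(v_{W_i}*\varphi_{2g_i})(y)
-s^{-3/2}e^zQ_W(z)+O(s^{-3/2}e^{-c\rr}).
\end{equation}

Fix a large integer $L=e^{s_0}$. Split $W$ repeatedly until all leaves have
length $L$, except possibly one of length less than $2L$. Choose a leaf with
probability proportional to its length. Let $B$ be an independent Brownian
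motion of variance $2$ per unit time, started from $y$ at time $s$ and run as
time decreases. Observe $B$ at the logarithmic lengths of the successive
windows containing the leaf, and stop it when it is seen outside the corridor
\begin{equation}\label{corr}
b-\rr^{0.1}<B<b+\rr^{0.8}.
\end{equation}
Dropping $Q$ and iterating \eqref{rec}, we obtain
\begin{equation}\label{duh}
v_W(y)\le E\bigl[v_{\rm leaf}(B);\ \text{not stopped}\bigr]+{\rm Err},
\end{equation}
where Err collects the errors in \eqref{rec} and the values of $v$ at the
stopping time.

\emph{Step 3. A ballot estimate.} Let $s'\le s/2$, $T=s-s'$ and
$h=b+k\rr^{0.1}$ with $|k|\le2$. Let $0<x\le2\rr(s)^{0.8}$ and
$0<x'\le2s'^{\,0.8}$. The density for $B$ to go from $h(s)+x$ to $h(s')+x'$
while staying above $h$ at all times is
\begin{equation}\label{ballot}
\varphi_{2T}(x-x')\,(1-e^{-xx'/T})\,
\exp O\bigl(\rr(s)^{-0.1}+s'^{\,-0.1}\bigr).
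\end{equation}
Indeed, by Girsanov's formula the last factor is the expectation of
$\exp(O(|\int h'\,d\mathcal R|+\int h'^2))$, where $\mathcal R$ is a
three-dimensional Bessel bridge from $x$ to $x'$. We have
$|h'|\le C\rr^{-0.9}$ and $|h''|\le C\rr^{-1.9}$, apart from a jump of $h'$ of
size $O(\rr^{-0.9})$ at $\frac12\log N$. Moreover, $\mathcal R$ is at most the
linear interpolation of its endpoints plus the norm of a centred Brownian
bridge, whose sub-Gaussian norm is $O(\sqrt\rr)$ at each time. Integration by
parts gives \eqref{ballot}.

If two consecutive observations lie above $b-\rr^{0.1}$, then $B$ stays above
$b-2\rr^{0.1}$ between them with conditional probability
$1-O(e^{-c\rr^{0.2}})$. So \eqref{ballot} with $k=-2$ also bounds the density of
the unstopped walk from above. Put $\bar z=z_++\rr^{0.1}$. The probability of
not being stopped by a time $s'\le s/2$ is then at most
$C\bar z\,s'^{\,1.6}s^{-3/2}$.

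\emph{Step 4. Proof of \eqref{crude} and \eqref{sharp}.} We use induction on
$|W|$. Let $z\le\rr^{0.7}$, and consider an observation time $s'$, with
$\rr'=\rr(s')$. A visit to the corridor, or an exit below it, adds at most
$Cs'^{\,-3/2}e^{-c\rr'^{0.1}}$ to Err.

At an exit above the corridor, $v$ is at most its value on the upper wall times
the exponential of the overshoot. The overshoot is at most a Gaussian step plus
a constant. If $s'\le\frac12\log N$, the value on the wall is at most
$Ce^{-cs'^{0.6}}$ by \eqref{chernoff}. Otherwise it is at most
$s'^{\,-3/2}\rr'^{\,20}$ by induction. In that case $s-s'\le\rr'$, so the exit
has probability at most $e^{-c\rr'^{0.6}}$.

Sum over $s'$, using Step 3 when $s'\le s/2$ and the inequality
$\rr'\ge\rr/2$ otherwise. We get
\begin{equation}\label{err}
{\rm Err}\le C\bar z\,s^{-3/2}\bigl(e^{-cs_0^{0.1}}+e^{-c\rr^{0.1}}\bigr).
\end{equation}
For fixed $L$, the main term of \eqref{duh} is at most $C\bar zs^{-3/2}$. This
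proves \eqref{sharp}.

It remains to prove \eqref{crude} when $\rr<s^{0.1}$. Cut $W$ into $O(e^g)$
windows $U$ of logarithmic ratio $g=\rr^2+O(1)$, so that $\rr_U=\rr+g$. Slice
the event according to the integer part $l$ of $Y_U-m(s_U)$. The slice $l$
requires $G>2g+z-l-C$. For $0\le l\le3g/2$, Lemma~\ref{L5}(b) with the optimal
$a$ bounds its total contribution by
$$
Ce^{-z}e^{-(z-l)^2/4g}\,e^lT_U(l)+Cge^{-g/20}.
$$
The values $l<0$ contribute $Ce^{-z}$ altogether. The values $l>3g/2$
contribute at most $C\rr_U^{20}e^{-g/2}$, by induction. Use \eqref{sharp} for
$l\le\rr_U^{0.7}$. For larger $l$ use \eqref{crude}, and note that the Gaussian
factor is then at most $e^{-c\rr^{0.8}}$. The sum is at most $C\rr^4e^{-z}$,
which closes the induction.

\emph{Step 5. Pairs.} We claim that
\begin{equation}\label{pair}
Q_W(z)\le e^{-(1+c)z},\qquad \rr^{0.1}\le z\le\rr^{0.8}.
\end{equation}
Let $\varepsilon=1/5000$. Cut $W_1$ and $W_2$ into pieces of logarithmic ratio
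$g=\varepsilon z+O(1)$. For a single piece $U$, slice as above with $a=1$ and
$l\le2z$. This gives
$$
\PP\bigl(\max_UH>X_W+m(s)+z\bigr)\le C\rr^{21}e^{-g-z}.
$$
We may therefore discard the leftmost pieces of $W_1$ and $W_2$.
Lemma~\ref{L5}(b) with $a=\pm1/(40\varepsilon)$ gives
$\PP(|X_U-X_W|>z/20)\le Ce^{-3z}$, so we may discard these events as well.

For a remaining piece $U$, let $U^-$ be its left neighbour and put
$$
\mathcal B_U=\bigl\{\max_UH-X_{U^-}>m(s)+0.95z\bigr\}.
$$
What is left of the event defining $Q_W$ implies
$\mathcal B_U\cap\mathcal B_{U'}$ for some $U\subset W_1$ and $U'\subset W_2$.
By \eqref{crude} and the preceding tail bound,
$\PP(\mathcal B_U)\le C\rr^{20}e^{-0.85z}$. For $x'<x$, the difference
$H(x)-H(x')$ is a decreasing function of the occupation numbers between $x'$
and $x$. Hence $\mathcal B_U$ and $\mathcal B_{U'}$ are decreasing events on
disjoint sets of sites. By negative association, the sum over all pairs is at
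most $C\rr^{40}e^{2\varepsilon z-1.7z}$. This proves \eqref{pair}.

\emph{Step 6. The asymptotics.} Raise the lower wall in \eqref{corr} to
$b+\rr^{0.1}$, and drop the nonnegative exit terms. By \eqref{pair}, the
iteration of \eqref{rec} now gives the reverse of \eqref{duh}, with an error
bounded as in \eqref{err}.

Let $W$ and $z$ be as in \eqref{asym}, and let $N\to\infty$. Then $T\sim s$,
and the first two factors of \eqref{ballot} are asymptotic to
$xx'/(2\sqrt\pi\,s^{3/2})$. If $x'\le2s_0^{0.7}$, the bound on $\mathcal R$ in
Step 3 shows that the upper wall is hit with a relative probability that tends
to zero as $r,s_0\to\infty$.

For a window $U$ of length $L$ at $Nu$, put
$$
\kappa_L(u)=\frac1{2\sqrt\pi}\lim_{N\to\infty}\int_0^{s_0^{0.7}}y\,v_U(y)\,dy .
$$
By the local convergence to the sine process, this limit is uniform and
continuous in $u$. By \eqref{chernoff}, the values $y>s_0^{0.55}$ at the leaves
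are negligible. By \eqref{sharp}, the integral of $v_U$ over the rest of the
corridor is $O(s_0^{-0.4})$. So it makes a difference $O(s_0^{-0.3})$ whether
$x'$ is measured from one of the lower walls or from zero. Also $x\sim z$ as
$r\to\infty$. The two bounds therefore give
$$
\limsup_{r\to\infty}\limsup_{N\to\infty}\sup_z
\Bigl|\frac{T_W(z)}{ze^{-z}}-\kappa_L(u)\Bigr|
\le\varepsilon_L\bigl(1+\kappa_L(u)\bigr),\qquad \varepsilon_L\to0,
$$
uniformly in $u$. The ratio on the left does not depend on $L$ and is bounded,
by \eqref{sharp}. Hence the functions $\kappa_L$ are bounded and uniformly
Cauchy. Their limit $\kappa$ satisfies \eqref{asym}.

\emph{Step 7. Positivity of $\kappa$.} We apply the lower bound to a smaller
maximum. Take a fixed grid of leaves of length $L$, a multiple of $8$. Inside
the fifth eighth of each leaf $U$, mark a window $U^\circ$ whose logarithmic
ratio to $U$ is $g=s_0^{0.4}+O(1)$. For unions $W$ of leaves, replace
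$\max_WH$ by
$$
\max_{U^\circ\subset W}X_{U^\circ}+2s_0-g\ \le\ \max_WH+2s_0 .
$$
With $a=1+y/2s$, Lemma~\ref{L5}(b) bounds the new tail probability by
$$
C\exp\bigl((s-s_0)(a-1)^2+ga(a-1)-ay\bigr).
$$
As $g\le\sqrt{s_0}$, this gives \eqref{chernoff} with a constant independent of
$L$. The same is true for eighths of leaves.

Steps 2--5 now apply to the new maximum. The only change is in Step 5, when the
pieces would be shorter than $L$. We then use eighths of leaves, and the two
discarded pieces contain no marked window. The constant in \eqref{sharp} may now
depend on $L$. This matters only for $s>\frac12\log N$, where we let
$r\to\infty$ before $L$. Thus the lower bound holds with the error
$O(e^{-cs_0^{0.1}})$ from \eqref{err}.

By repeated use of Lemma~\ref{L5}(a), the law of $X_{U^\circ}-X_U$ is within
$e^{-cs_0}$ of the normal law of variance $2g$, in the Kolmogorov distance. So
the integral of the new function $v_U$ over $[g/2,2g]$ tends to $1$ as
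$L\to\infty$. For large $L$ the main term, which is of order at least $g$,
exceeds the error. Removing the shift $2s_0$ gives $\kappa>0$. \qed

\sect{6. LOCAL MAXIMA AND THE GAUSSIAN FIELD}

Let $\xi_1$ be a further independent standard normal variable, and put
$\Gamma=\pi\tD+2\xi_1\sin\theta$. The covariance of $\Gamma$ is
$-2\log|u-u'|$ plus a smooth function on $(-2,2)^2$. Kerov's theorem, applied
given $|\lambda|$, shows that $\int H(Nu)w(u)\,du\to\langle\Gamma,w\rangle$ for
polynomials $w$, jointly with $(|\lambda|-N^2)/N\to\xi_1$. With probability
tending to one, $H(Nu)=0$ for $|u|>3$. So Lemma~\ref{L1} extends the
convergence to continuous $w$, and to arcsine densities on intervals in $I_0$.

In this section $U$ and $V$ denote closed dyadic subintervals of $I_0$. Pass to
a subsequence along which all the variables $\max_{NU}(\pm H)-m(\log N)$
converge in law in $[-\infty,\infty]$, jointly with the field. Call their limits
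$M^\pm(U)$, and write $P,E$ for the limit law. Moving the endpoints of $NU$ by
$O(1)$ has no effect, since $H$ is Lipschitz and has variance $O(\log N)$ at
each point of the bulk. We treat $M=M^+$; the case of $M^-$ is the same.

Let $\Gamma_U$ be the average of $\Gamma$ against the equilibrium measure of
$U$, that is, the probability measure on $U$ giving the least variance
$\sigma_U^2$. Its covariance with every average over $U$ equals $\sigma_U^2$.
Along nested intervals the $\Gamma_U$ therefore have independent increments.
Comparison with the arcsine law shows that
$\sigma_U^2=2\log(1/|U|)+k(u)+O(|U|)$ with $k$ smooth. It also shows that
$\Gamma_U$ differs from the arcsine average by a variable of variance $O(|U|)$.
Consequently Proposition~\ref{P1} holds, with slightly changed constants and
ranges, for
$$
P\bigl(M(U)-\Gamma_U>-2r+z\bigr),\qquad r=\log(1/|U|).
$$

\begin{lemma}\label{L6}
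Let $\mathcal H_U$ be generated by the averages of $\Gamma$ over $U$ and by the
$M(U')$ with $U'\subset U$. Given $\mathcal H_U$, the field $\Gamma$ has the
same law as given its averages over $U$ alone. Moreover,
$$
E[\xi_k\,|\,\mathcal H_U]=\sigma_U^{-2}\Cov(\xi_k,\Gamma_U)\,\Gamma_U+\xi_k',
$$
where $\xi_k'$ is Gaussian, independent of $\Gamma_U$, and has variance
$O_k(|U|^2)$.
\end{lemma}

\pf For $\phi\in C_c^\infty(-2,2)$ put
$\Gamma[\phi]=\pi^{-1}\langle\Gamma,|D|\phi\rangle$. Its covariance with
$\langle\Gamma,w\rangle$ is $2\int\phi w$. Suppose that the support of $\phi$ is
disjoint from $U$. Use \eqref{loop} with $f(x)=\phi(x/N)/\sin\theta$. Take for
$\Theta$ a bounded continuous function $\Psi$ of finitely many maxima inside
$NU$, multiplied by $\exp(i\int H(Nu)w(u)\,du)$ with $w$ smooth. By
Lemma~\ref{L3}, in the limit
$$
E\bigl[\Gamma[\phi]\,\Psi e^{i\Xi}\bigr]
=i\Cov(\Gamma[\phi],\Xi)\,E[\Psi e^{i\Xi}],\qquad \Xi=\langle\Gamma,w\rangle .
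$$
By continuity this holds for every $\Xi$ in the Gaussian space of $\Gamma$. The
variables $\Gamma[\phi]$ span the orthogonal complement of the averages over
$U$, because smooth functions supported off $U$ are dense among the $H^{1/2}$
functions that vanish on $U$. Solving the resulting differential equation for
characteristic functions gives the first claim.

On $U$, the covariance of $\xi_k'$ with $\Gamma(u)$ is a smooth function of size
$O(|U|)$ with bounded derivative. It extends to a function of $H^{1/2}$ norm
$O(|U|)$, which proves the second claim. \qed

\begin{lemma}\label{L7}
Given $\Gamma$, the pairs $(M^+(U),M^-(U))$ attached to pairwise disjoint
intervals $U$ are independent.
\end{lemma}

\pf Consider the reversible chain of \cite{BO}, which adds boxes at rates
$N^2\mu(x)$ and removes them at rates $\nu(y)$. Let $-\mathcal K$ be its
generator on $L^2(\PP)$. Let $\Theta_1,\Theta_2$ be real functions bounded by
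$1$ that depend on $H$ on two bulk intervals at distance $dN$, with $d>0$
fixed.

Multiplication by $\sqrt{\PP}$ turns $\mathcal K$ into the operator
$|\lambda|+N^2-N\sum_xT_x$ on $\ell^2$ of partitions. Here $T_x$ adds or removes
a box of content $x$, when this is possible. Regard the number of boxes of
content $x$ as a spin at the site $x$. Then $|\lambda|$ is a sum of single-site
terms, $T_x$ involves only three adjacent sites, and $\|T_x\|\le1$. For such a
Hamiltonian, the Lieb--Robinson bound \cite{LR,NSY} states that the commutator
of $\Theta_1$ with $\Theta_2$ evolved for time $t$ has norm at most
$CN\sum_{k\ge dN/3}(CNt)^k/k!$. Taking its expectation in the ground state
$\sqrt{\PP}$ gives, for some $t_0=t_0(d)>0$,
$$
\int_0^{t_0}\bigl|\langle\Theta_1,\sin(t\mathcal K)\Theta_2\rangle\bigr|\,
\frac{dt}t\longrightarrow0 .
$$
Since $\mathcal K\ge0$, we have
$$
1-e^{-\varepsilon\mathcal K}=\frac2\pi\int_0^\infty
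\frac{\varepsilon^2\sin(t\mathcal K)}{t(t^2+\varepsilon^2)}\,dt .
$$
Therefore
\begin{equation}\label{fred}
\limsup_{N\to\infty}\bigl|\langle\Theta_1,
(1-e^{-\varepsilon\mathcal K})\Theta_2\rangle\bigr|\le\varepsilon^2/t_0^2 .
\end{equation}

Next we diagonalize $\mathcal K$. For a partition $\rho$ with no parts equal to
$1$, let $p_\rho^\#(\lambda)$ be the falling factorial
$|\lambda|^{\downarrow|\rho|}$ times the normalized character of $\lambda$ on
the class $\rho$. By the branching rules, adding a box preserves $p^\#_\rho$ in
expectation, and removing one multiplies it by $1-|\rho|/|\lambda|$. So the
products of $p_\rho^\#$ with the Charlier polynomial of degree $k$ in
$|\lambda|-|\rho|$ form an orthogonal eigenbasis, with eigenvalues $|\rho|+k$.
By Kerov's theorem in the form of \cite[Sects.~6,\,7]{IO}, the normalized basis
functions converge in law, jointly with the field, to the normalized products
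of Hermite polynomials in $\xi_1,\xi_2,\dots$. These form an orthonormal basis
of $L^2(\Gamma)$.

Now let each $\Theta_i$ be a continuous function of finitely many maxima and
smooth integrals of the field. Expand
$\langle\Theta_1,e^{-\varepsilon\mathcal K}\Theta_2\rangle$ in the eigenbasis,
and let first $N\to\infty$ and then $\varepsilon\to0$. By \eqref{fred}, the
limit variables satisfy
$$
E[\Theta_1\Theta_2]=E\bigl[E(\Theta_1|\Gamma)\,E(\Theta_2|\Gamma)\bigr].
$$
Fix a point between the two groups of maxima. Test functions supported away from
this point and from $\pm2$ generate the whole $\sigma$-field of $\Gamma$.
Enlarging $I_0$ if necessary, we may absorb functions of the corresponding
integrals into $\Theta_1$ and $\Theta_2$. Hence the maxima to the left and to
the right of the point are conditionally independent. The lemma follows by
induction on the number of intervals. \qed

Put $D_V=2\log(1/|V|)-\Gamma_V$. The next lemma is where the integrality of the
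diagram is averaged out.

\begin{lemma}\label{L8}
Fix $y$ and $\beta$. Let $|V|=e^{-r}\to0$, let $u\in V$, and let $U$ be a half
of $V$.

{\rm(a)} $P(M(U)>y)\le r^C|V|$ and
$P(M(U)>y,\ D_V\ge r^{0.6})\le e^{-r^{0.1}}|V|$.

{\rm(b)} Outside a family of intervals $V$ of total length $O(e^{-r/2})$,
$$
P(M(U)>y\,|\,\Gamma_V)=
\begin{cases}
(\frac12+o(1))\,\kappa(u)\,D_Ve^{-D_V-y},& r^{0.4}\le D_V\le r^{0.6},\\
O(r^{0.4}e^{-D_V}),&-\beta\le D_V\le r^{0.4}.
\end{cases}
$$
\end{lemma}

\pf Write $X=\Gamma_U$, $\sigma=\sigma_U$ and $Y=M(U)-X$. Let $\widetilde E_a$
be the expectation tilted by $e^{aX-a^2\sigma^2/2}$. Let $\Psi$, with
$|\Psi|\le1$, be a continuous function of $Y$ multiplied by $e^{ikX}$, where
$k\in\mathbb Z$. Since $e^{iH}$ is nonrandom at integers, $\Psi$ is a limit of
pattern functions on $NU$.

Changing $N$ by $\alpha/2$ tilts the limit law by $e^{\alpha\xi_1-\alpha^2/2}$.
By Lemma~\ref{L2}, this changes $E\Psi$ by $O(|\alpha|e^{-r})$. Condition the
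tilt on $\mathcal H_U$ and use Lemma~\ref{L6}. It becomes the product of a tilt
in $X$, with $a\asymp\alpha/r$, and an independent tilt in $\xi_1'$. The latter
is within $O(|\alpha|e^{-r})$ of $1$ in $L^1$. So, for all real $a$,
\begin{equation}\label{real}
|\widetilde E_a\Psi-E\Psi|\le C|a|\,re^{-r}.
\end{equation}

(a) By \eqref{real} and \eqref{crude}, for $0\le z\le3r/2$,
$$
P(Y>-2r+z,\ X>2r-z-C)\le C'r^{20}|V|\bigl(e^{-z^2/4r}+e^{-r/16}\bigr).
$$
Also $P(X>2r-C)\le C'|V|$ and $P(Y>-r/2)\le Cr^{20}e^{-3r/2}$. Summing over
integers $z$ gives the first bound. For the second, only $z\ge r^{0.6}/2$
matters, because $X-\Gamma_V$ is Gaussian with bounded variance.

(b) The function $\Phi(z)=E[\Psi e^{zX-z^2\sigma^2/2}]-E\Psi$ is entire. It is
bounded by \eqref{real} on the real line, and by
$Ce^{r({\rm Im}\,z)^2}$ in horizontal strips. Apply the three lines theorem to
$\Phi(z)e^{-z^2}$ in the strips $0\le\pm{\rm Im}\,z\le3/4$. For $|a|\le2$ and
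$|\tau|\le1/2$ it gives
\begin{equation}\label{cplx}
\widetilde E_a[\Psi e^{i\tau X}]=E\Psi\cdot\widetilde E_ae^{i\tau X}
+O(e^{-r/5}),
\end{equation}
because $-(\frac34-|\tau|)(\frac43-|\tau|)<-\frac15$.

Let $\chi$ be a smooth cutoff with compact support and bounded derivative, and
take $\Psi=\chi(Y)e^{i\omega Y}e^{ikX}$ with $k\ne0$. For finite $N$, with
arcsine averages, compare this variable for $NU$ and for $NU+1$. Their
difference tends to zero in probability. On the other hand, let
$2\cos\theta_0\in V$. For $x\in NU$, the value $H(x+1)$ equals $H(x)$ computed
from the translated particles, plus $2\theta_0+O(e^{-r})$. So Lemma~\ref{L2}
gives, for arcsine averages,
$$
|1-e^{2ik\theta_0}|\,|E\Psi|\le C(1+|\omega|+|k|)\,e^{-r}.
$$
Call $V$ exceptional if it contains no point with
$|1-e^{2ik\theta_0}|\ge e^{-r/2}k^{-2}$ for all $k\ne0$. The exceptional
intervals have total length $O(e^{-r/2})$. For the others,
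$|E\Psi|\le Ce^{-r/2}(1+|\omega|+|k|)^3$. This bound persists for the
equilibrium average.

Write an arbitrary real frequency as an integer plus a number in
$[-\frac12,\frac12]$. Then \eqref{cplx} yields, for all $\omega$ and $\tau$,
\begin{equation}\label{llt}
\widetilde E_a[\chi(Y)e^{i\omega Y+i\tau X}]
=E[\chi(Y)e^{i\omega Y}]\,\widetilde E_ae^{i\tau X}
+O\bigl(e^{-r/5}(1+|\omega|+|\tau|)^3\bigr).
\end{equation}

Put $v=\sigma^2-\sigma_V^2=2\log2+O(e^{-r})$ and $a=x/\sigma^2$. By
Lemma~\ref{L6},
$$
P(M(U)>y\,|\,\Gamma_V=x)=\widetilde E_a\Bigl[\mathbf 1\{Y+X>y\}\,
\frac{\varphi_v(X-x)}{\varphi_{\sigma^2}(X-x)}\Bigr].
$$
By \eqref{real} and \eqref{crude}, we may restrict to $|Y+2r|\le r$ with an
error $e^{-cr}$. Bound the indicator above and below by smooth steps of width
$1/r$, and apply Fourier inversion and \eqref{llt}. Up to an error $e^{-cr}$
and a change of $y$ by $O(1/r)$, the result is
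$\int P(Y>y-t)\,\varphi_v(t-x)\,dt$. Now \eqref{sharp} and \eqref{asym} give
(b). \qed

\sect{7. LINK WITH KEROV'S PROCESS: PROOF OF THEOREM 2}

Call $V$ \emph{$\beta$-good} if $D_{V'}\ge-\beta$ for all dyadic $V'$ with
$V\subset V'\subset I_0$. Let $Z_j^\beta$ be the measure that gives mass
$(D_V)_+e^{-D_V}$, spread uniformly, to each $\beta$-good $V$ of length
$2^{-j}$. Let $\mathcal V_j$ count the intervals of length $2^{-j}$ that are not
good although all their ancestors are.

The weight $e^{-D_V}$ has mean of order $|V|$. Under this weight, the values of
$D$ along the ancestors of $V$ form a centred Gaussian walk plus a bounded
deterministic term. We use the classical ballot estimates for such a walk (see,
e.g., \cite{BL}). It stays above $-\beta$ for $j$ steps and ends below $w\ge
-\beta$ with probability at most $C(1+\beta)(1+\beta+w)^2j^{-3/2}$. For large
$\beta$, the expectation of its final height on the event of staying above
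$-\beta$ is of order $\beta$. Hence, for large $\beta$ and $j$, and $w\ge0$,
\begin{gather}
E\sum_{V\ {\rm good}}e^{-D_V}\mathbf 1\{D_V\le w\}\le C_\beta(1+w)^2j^{-3/2},
\qquad c|I|\le EZ_j^\beta(I)\le C_\beta,\label{top}\\
E\mathcal V_j\le C(1+\beta)e^{-\beta}j^{-3/2}.\nonumber
\end{gather}
In particular, the event $\mathcal E_\beta$ that all intervals are $\beta$-good
has probability tending to $1$ as $\beta\to\infty$.

\emph{The intensity of high points.} Let $I$ be dyadic. Let $\mathcal N_j(I,y)$
count the intervals $U\subset I$ of length $2^{-j}$ with $M(U)>y$, and let
$\mathcal N_j^\beta(I,y)$ count those among them whose parent is $\beta$-good.
Let $F$ be a bounded Lipschitz function of finitely many $\xi_k$. We claim that
\begin{equation}\label{weak}
E\bigl[F\,\mathcal N_{j+1}^\beta(I,y)\bigr]
=e^{-y}E\Bigl[F\int_I\kappa\,dZ_j^\beta\Bigr]+o(1),\qquad j\to\infty .
\end{equation}
In the term that belongs to a parent $V$, replace $\xi_k$ by $\xi_k-\xi_k'$,
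with $\xi'_k$ given by Lemma~\ref{L6} for $V$. By Gaussian tails and
Lemma~\ref{L8}(a), the total error tends to zero. The joint law of these
variables and of the ancestral averages, given $\mathcal H_V$, depends only on
$\Gamma_V$. So the indicator of $M(U)>y$ may be replaced by its conditional
probability given $\Gamma_V$, and we apply Lemma~\ref{L8}. The exceptional
intervals and the range $D_V\ge r^{0.6}$ are negligible on both sides of
\eqref{weak}, by Lemma~\ref{L8}(a) and Gaussian tails. By \eqref{top}, the range
$D_V\le r^{0.4}$ contributes $O(r^{-0.3})$. This proves \eqref{weak}.

The sequence $\mathcal N_j^\beta-\sum_{i\ge j}\mathcal V_i$ is nondecreasing and
has bounded expectations. So $\mathcal N_j^\beta$ converges in $L^1$ to some
$\mathcal N^\beta$. By \eqref{weak} and the continuity of $\kappa$,
$$
E[\mathcal N^\beta(I,y)\,|\,\Gamma]=e^{-y}\int_I\kappa\,dZ^\beta,
$$
where $Z^\beta$ is the function of $\Gamma$ determined by
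\begin{equation}\label{defZ}
E[F\,Z^\beta(I)]=\lim_{j\to\infty}E[F\,Z_j^\beta(I)].
\end{equation}
Thus $Z^\beta$ does not depend on the subsequence chosen in Sect.~6. Put
$Z=Z(\Gamma)=\sup_\beta Z^\beta$. On $\mathcal E_\beta$ we have
$\mathcal N_j=\mathcal N_j^\beta$ and $Z=Z^\beta$. So $Z$ is finite and
\begin{equation}\label{int}
\sum_{U\subset I,\ |U|=2^{-j}}P(M(U)>y\,|\,\Gamma)\longrightarrow
e^{-y}\int_I\kappa\,dZ\quad\text{a.s.}
\end{equation}

Along a nested sequence of dyadic intervals, a finite limiting count eventually
equals $0$ or $1$. The right-hand side of \eqref{int} therefore has limit at
most $1$ along every such sequence. This holds for every $y$, so letting
$y\to-\infty$ shows that $Z$ has no atoms. In particular, the largest term of
the sum in \eqref{int} tends to zero.

\emph{Covariance and positivity.} Let $\phi$ be a finite combination of the
functions $\sin k\theta$. Adding $\phi$ to $\Gamma$ lowers $D_V$ by
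$\phi(u)+O(|V|)$. It moves the barrier by at most $\|\phi\|_\infty$. The change
in the linear factor $D_V$ is negligible by \eqref{top}. In \eqref{defZ}, take
$F$ with compact support in coordinates that include those of $\phi$, and change
variables. We get
$$
e^\phi Z^{\beta-\|\phi\|_\infty}(\Gamma)\le Z^\beta(\Gamma+\phi)
\le e^\phi Z^{\beta+\|\phi\|_\infty}(\Gamma),
$$
and hence $Z(\Gamma+\phi)=e^\phi Z(\Gamma)$ almost surely. The event
$\{Z(I)>0\}$ is thus invariant under shifts of finitely many $\xi_k$, so its
probability is $0$ or $1$. By \eqref{top} it is $1$. It also follows that the
measures
$$
Z_\pm=e^{\mp2\xi_1\sin\theta}Z(\pm\Gamma)
$$
are functions of $\xi_2,\xi_3,\dots$ alone. We write $\kappa_\pm$ for the
functions of Proposition~\ref{P1} for $\pm H$.

\emph{The poissonized limit.} By Lemma~\ref{L8}(a), an exceedance in a shrinking
neighbourhood of a fixed point has vanishing probability. So Lemma~\ref{L7}
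extends to intervals with disjoint interiors. By the same lemma, the expected
number of $U$ in which both $M^+$ and $M^-$ exceed given levels tends to zero,
because one of $\pm\Gamma_V$ is nonpositive. The conditional probability that no
exceedance occurs is a product over the intervals $U$, and \eqref{int} gives
\begin{equation}\label{poisson}
P\bigl(M^\pm(I_i)\le y_i^\pm\ \text{for all }i,\pm\,\big|\,\Gamma\bigr)
=\exp\Bigl(-\sum_{i,\pm}e^{-y_i^\pm}\!\int_{I_i}\kappa_\pm\,
e^{\pm2\xi_1\sin\theta}\,dZ_\pm\Bigr).
\end{equation}
This is proved for dyadic $I_i$, and extends to all intervals by monotonicity.
The right-hand side is the same for every subsequence, so the convergence holds
as $N\to\infty$. Since $I_0$ is arbitrary, $\kappa_\pm$ and $Z_\pm$ are defined
on all of $(-2,2)$.

\emph{De-poissonization.} Take $N=\sqrt n$. Then $H(Nu)=\pi\tD_n(u)$ on
partitions of $n$. Let $\Theta$ be a bounded continuous function of the centred
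maxima and of finitely many integrals against nonnegative test functions.
Suppose that $\Theta$ is increasing in these integrals and in the maxima of $H$,
and decreasing in the maxima of $-H$. Then $\Theta$ is increasing under
inclusion of diagrams. The transition probabilities $\mu$ couple $P_k$ and
$P_{k+1}$ monotonically. Hence
$$
\EE\bigl[\Theta\,\big|\,n-\varepsilon\sqrt n\le|\lambda|\le n\bigr]
\le E_n\Theta\le
\EE\bigl[\Theta\,\big|\,n\le|\lambda|\le n+\varepsilon\sqrt n\bigr].
$$
Let $n\to\infty$ and then $\varepsilon\to0$. The conditional law
\eqref{poisson} is continuous in $\xi_1$, so both bounds tend to the value at
$\xi_1=0$. Such functions $\Theta$ determine convergence in law. Finally
$m(\log N)=a_n+\frac32\log2$. Theorem~\ref{th2} follows with
$c_\pm=2^{3/2}\kappa_\pm$, and Theorem~\ref{th1} is the case $q=1$, $F=1$.
\qed

\begin{remark}\normalfont
Theorem~\ref{th2} also locates the maximum. The position of the largest value of
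$\tD_n$ in $I$ converges in law, jointly with the field. Given $\tD$, its limit
is distributed according to the normalized restriction of $c_+\,dZ_+$ to $I$.
Thus Kerov's process, although it has no pointwise values, determines the
conditional law of both the position and the height of the extreme deviation.
\end{remark}

\end{document}
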